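\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}

\title[On Kanai's conjecture without pinching]{On Kanai's conjecture for frame flows without pinching or ergodicity}
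\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold with negative sectional curvature and dimension $n$. The stable, unstable and flow directions of its frame flow span a continuous connection $\mc{H}$ on the frame bundle. Kanai conjectured that $\mc{H}$ is differentiable only if $(M,g)$ is locally symmetric. We prove this when $\mc{H}$ is of class $C^2$, $n\geq 7$ and $n\neq 8,12,16$. We assume neither a pinching condition nor ergodicity of the frame flow, so the theorem characterizes complex and quaternionic hyperbolic manifolds as well as real hyperbolic ones. The earlier results of Kanai and Beaufort concern strictly $1/4$-pinched metrics.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Regularity of the dynamical connection}

Let $(M,g)$ be a smooth closed connected Riemannian manifold with \emph{negative sectional curvature} and dimension $n\geq 3$, and put $d:=n-1$. The geodesic flow $(\varphi_t)_{t\in\R}$ on the unit tangent bundle $SM$ is Anosov:
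\[
T(SM)=\R X\oplus E_s\oplus E_u ,
\]
where $X$ is its generator. Sending an orthonormal frame to its first vector makes the frame bundle $FM$ a principal $\mathrm{O}(d)$-bundle over $SM$. The \emph{frame flow} $(\Phi_t)_{t\in\R}$ moves a frame by parallel transport along the geodesic tangent to its first vector. It is partially hyperbolic, and its strong stable and unstable bundles $E_s^{FM}$, $E_u^{FM}$ project isomorphically to $E_s$, $E_u$. If $X^{FM}$ is its generator, then
\[
\mc{H}:=\R X^{FM}\oplus E_s^{FM}\oplus E_u^{FM}
\]
is a flow-invariant principal connection on $FM\to SM$, called the \emph{dynamical connection}. A priori it is only H\"older continuous. It is smooth when $(M,g)$ is locally symmetric, because the flow on the holonomy bundle is then homogeneous.

For the geodesic flow, the theorems of Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG} show that $E_s$ and $E_u$ are smooth only for locally symmetric metrics. The sum $E_s\oplus E_u$, on the other hand, is always smooth. Kanai \cite{Kan93} discovered that for the frame flow the regularity of the \emph{sum} is already restrictive. His conjecture, in the form given in \cite[Conjecture 1.1]{Bea}, is that $(M,g)$ is locally symmetric whenever $\mc{H}$ is $C^1$.

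Kanai's work, together with \cite{BCG}, settles the case where $n=3$, the curvature is strictly $1/4$-pinched and $\mc{H}$ is $C^2$. Beaufort \cite{Bea} treated $\delta$-pinched metrics with $\delta>1/4$ for which $\mc{H}$ is $C^{1/\sqrt{\delta}}$, when $n$ is odd, or when $n\neq 4,8$ and the frame flow is ergodic. Zhang--Zhang \cite{ZZ} have since proved ergodicity under strict $1/4$-pinching. In these results the pinching is needed to construct holonomies for the derivative cocycle, and the conclusion is always that the curvature is constant. The other symmetric spaces are not strictly $1/4$-pinched, and their frame flows are not ergodic. The removal of the pinching hypothesis is raised as an open problem in \cite[\S1.5]{Bea}.

Our result is the following.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a smooth closed connected Riemannian manifold with negative sectional curvature and dimension $n\geq 7$, $n\neq 8,12,16$. If the dynamical connection $\mc{H}$ is of class $C^2$, then $(M,g)$ is locally symmetric.
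\end{theorem}

For instance, a closed negatively curved K\"ahler manifold of complex dimension $5$, $7$ or at least $9$ has a $C^2$ dynamical connection if and only if it is complex hyperbolic.

Theorem \ref{thm:main} falls short of the full conjecture in two respects. We need $C^2$ regularity, as Kanai did, because we use the Bianchi identity. We also exclude the dimensions $n\leq 6$ and $n=8,12,16$, in which the sphere $S^{n-1}$ admits structure groups that are too small for our argument. In particular, the Cayley hyperbolic plane is not covered.

The last line of the proof uses the recent solution of Katok's entropy conjecture \cite{OAI}. When $\mc{H}$ is $C^\infty$, this can be replaced by \cite{BFL,BCG}; see Remark \ref{rem:smooth}.

\subsection{Proof ideas}

We do not construct holonomies for the derivative cocycle. The argument has three steps.

\begin{enumerate}[label=(\roman*),itemsep=4pt]
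\item \textbf{Algebraic topology:} An ergodic component of the frame flow reduces the structure group of $S^{d}$ to Brin's transitivity group $H$. This constraint was first exploited by Brin--Gromov \cite{BG}, and then in \cite{CLMS1,CLMS2}. We cannot determine $H$, which is the subject of Brin's holonomy conjecture \cite{Bri82}. We show instead that $H$ has a simple factor all of whose non-trivial representations have dimension greater than $d/2$.

\item \textbf{Differential geometry:} The curvature of $\mc{H}$ along this factor splits $E_s\oplus E_u$ into its kernel $E^0$ and a complement $E^1$, on whose stable and unstable parts the flow is conformal. The Bianchi identity gives a canonical torsion-free connection on $E^1$. This connection is only continuous, but its curvature is $C^1$.

\item \textbf{Hyperbolic dynamics:} The unstable line bundle $\det(E^1\cap E_u)$ then has a continuous invariant curvature form, which is exact. Stokes' formula shows that this form is non-degenerate. This forces $E^0$ to be generated by brackets of $E^1$, and the unstable Jacobian to be cohomologous to a constant. The use of invariant connections and invariant $2$-forms in this way goes back to \cite{Kan88,BFL,Ham}.
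\end{enumerate}

\subsection{Structure of the article}

The dynamical background is collected in \S\ref{sec:prelim}. In \S\ref{sec:top} we find the large simple factor and deduce a normal form for the curvature. The transverse connection is constructed in \S\ref{sec:conn}, and Theorem \ref{thm:main} is proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Invariant two-forms}

Let $\alpha$ be the Liouville $1$-form, and set $\omega:=d\alpha$ and $E:=E_s\oplus E_u=\ker\alpha$. The word \emph{invariant} refers to the geodesic flow unless another action is specified. By hyperbolicity, a continuous invariant $2$-form has $X$ in its kernel and vanishes on $E_s\times E_s$ and on $E_u\times E_u$. The same holds for forms with values in a bundle on which the flow acts isometrically.

The \emph{flip} $\iota(v):=-v$ reverses the flow and satisfies $\iota^*\omega=-\omega$. For $n\geq4$ and $j=1,2$, the Gysin sequence identifies $H^j(SM,\R)$ with $H^j(M,\R)$. Hence $\iota$ acts trivially on these groups.

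Exterior derivatives of continuous forms are taken in the sense of distributions. The next lemma is a variant of an argument from \cite{Ham}.

\begin{lemma}\label{lem:exact}
Let $a$ be a continuous $1$-form on $SM$ such that $\Psi:=da$ is continuous and invariant. Define $P\in\End E$ by $\Psi=\omega(P\cdot,\cdot)$, and let $\kappa$ be the average of $a(X)$ for the Liouville measure. Then $P-\kappa$ is nilpotent at every point.
\end{lemma}

\begin{proof}
Replacing $a$ by $a-\kappa\alpha$, we may assume $\kappa=0$. Write $\Psi^j\wedge\omega^{d-j}=c_j\,\omega^d$. The function $c_j$ is continuous and invariant, hence constant. By mollification, $a$ is a uniform limit of smooth forms whose differentials converge uniformly to $\Psi$. We may therefore apply Stokes' formula to $\alpha\wedge a\wedge\Psi^j\wedge\omega^{d-j-1}$, for $0\le j<d$. This gives
\[
c_{j+1}\int_{SM}\alpha\wedge\omega^d=\int_{SM}a\wedge\Psi^j\wedge\omega^{d-j}=c_j\int_{SM}a(X)\,\alpha\wedge\omega^d=0 .
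\]
Thus $(t\omega-\Psi)^d=t^d\omega^d$ for all $t$, and $0$ is the only eigenvalue of $P$.
\end{proof}

\subsection{Two rigidity theorems}

Both statements concern closed connected negatively curved manifolds of dimension at least $3$.

\begin{theorem}[Yue \cite{Yue}]\label{thm:yue}
If $\|d\varphi_t|_{E_u}\|\,\|(d\varphi_t|_{E_u})^{-1}\|$ is bounded uniformly on $SM\times\R$, then $(M,g)$ has constant curvature.
\end{theorem}

\begin{theorem}[\cite{OAI}]\label{thm:katok}
If the normalized Liouville measure is a measure of maximal entropy for the geodesic flow, then $(M,g)$ is locally symmetric.
\end{theorem}

\subsection{The transitivity group}\label{ssec:trans}

The hypothesis and the conclusion of Theorem \ref{thm:main} are unaffected by passing to a finite cover, so we assume that $M$ is oriented. By the work of Brin \cite{Bri75} (see also \cite{Lef}), there are a closed subgroup $H\leqslant\SO(d)$ and a smooth $\Phi_t$-invariant principal $H$-subbundle $Q\subset FM$ over $SM$ on which the frame flow is ergodic for the natural smooth measure. In particular, $Q$ is connected and contains a dense orbit.

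The quotient of $Q$ by the identity component of $H$ is a finite cover of $SM$. Since $\pi_1(SM)=\pi_1(M)$, it is the unit tangent bundle of a finite cover of $M$. We may thus assume that $H$ is \emph{connected}. Its Lie algebra is denoted by $\mf h$.

The connection $\mc H$ is tangent to $Q$. Indeed, the restriction of its connection form to $Q$, taken modulo $\mf h$, is an invariant $1$-form on $SM$ with values in the isometric bundle $Q\times_H(\mf{so}(d)/\mf h)$. It vanishes on $X$, and by hyperbolicity it vanishes on $E_s$ and $E_u$.

Let $\mc N\to SM$ be the bundle with fiber $v^\perp$ over $v$. The lift $(v,e_2,\dots,e_n)\mapsto(-v,e_2,\dots,e_n)$ of the flip reverses the frame flow and preserves $\mc H$. It sends the orbit closure $Q$ to an orbit closure, and hence to a translate $Qg$ with $g\in\mathrm O(d)$. Consequently the subbundle $Q\times_H\mf h\subset\mf{so}(\mc N)$ is preserved by the flip.

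\section{Topological reductions and the curvature of $\mc H$}\label{sec:top}

From now on $n\geq7$ and $n\neq8,12,16$.

\subsection{Topological reductions}

For an irreducible real representation $(V,\rho)$, we denote its commutant by $\F$. It is isomorphic to $\R$, $\C$ or $\HH$.

\begin{definition}
A compact simple Lie algebra $\mf s\not\simeq\mf{su}(2)$ is \emph{large} if every non-trivial irreducible real representation $(V,\rho)$ with $\dim V\leq d$ satisfies
\begin{equation}\label{eq:large}
\dim V>d/2,\qquad V\not\simeq\mf s,\qquad \Hom_{\mf s}(\mf s,\End V)=\{c\rho \mid c\in\F\}.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:top}
Let $\mc P$ be a reduction of the frame bundle of $S^d$ to a closed connected subgroup $H\leqslant\SO(d)$. Then $\mf h$ has a large simple ideal $\mf s$ such that the principal bundle associated with $\mc P$ through $H\to\mathrm{Int}(\mf s)$ is non-trivial.
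\end{proposition}

Let $k$ be the Radon--Hurwitz number of $n$. If $2^{4i+j}$, with $0\le j\le3$, is the largest power of $2$ dividing $n$, then $k=8i+2^j$. We have $k\leq 2^{4i+j}$, and in our range of dimensions $k\leq n/2$. Let $\tau\in\pi_{d-1}(\SO(d))$ be the clutching class of $TS^d$, and let $p:\SO(d)\to V_{d,k}$ be the projection to the Stiefel manifold of $k$-frames. We use the following results.

\begin{itemize}
\item The sphere $S^d$ has $k-1$, but not $k$, independent vector fields \cite{Ada}. In particular $p_*\tau\neq0$.
\item A simple compact connected group acting linearly and transitively on a sphere is a classical group in its defining representation, or $\mathrm G_2$ on $\R^7$, $\Spin(7)$ on $\R^8$, or $\Spin(9)$ on $\R^{16}$ \cite{MS,Bor}.
\item Let $d\geq9$, $d\neq15$, and let $G$ be $\SO(m)$ with $m\geq 7$, $\SU(m)$ with $m\geq3$, or $\Sp(m)$ with $m\geq2$. If $\tau$ is in the image of the map induced by a homomorphism $G\to\SO(d)$, then this homomorphism is the sum of the defining representation and a trivial one \cite[Theorem 2.1]{CC}.
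\end{itemize}

The comparison of dimensions with the connectivity of $V_{d,k}$ used below is in the spirit of \cite{Leo} and \cite[Proposition 3.1]{CC}. The splitting of a clutching class along the summands of a representation is used for $\mathrm{G}_2$ in \cite[\S3.1]{CLMS2}.

\begin{proof}[Proof of Proposition \ref{prop:top}]
The group $\pi_{d-1}(H)$ is the direct sum of the groups $\pi_{d-1}(S)$, where $S$ runs over the simply connected simple factors of $H$. The action of each $S$ on $\R^d$ is the pointwise product of its actions on the irreducible summands, each extended by the identity. Hence $\tau$ is a sum of classes indexed by pairs (factor, summand).

We can therefore choose a factor $S$ and an irreducible summand $U\subset\R^d$ with the following property. If $\tau_S\in\pi_{d-1}(S)$ is the component of the clutching class of $\mc P$, its image $x$ under $S\to\SO(U)\subset\SO(d)$ satisfies $p_*x\neq0$. In particular $\tau_S\neq0$. It remains to prove that the Lie algebra $\mf s$ of $S$ is large.

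Up to homotopy, $p$ is the evaluation on any chosen $k$-frame. We choose a frame with as many vectors as possible in $U^\perp$. The orbit map $S\to V_{d,k}$ is not null-homotopic, and $V_{d,k}$ is $(d-k-1)$-connected. It follows that
\[
k':=\dim U-(n-k)+1\geq1,
\]
and that
\begin{equation}\label{eq:orbit}
\text{every orthonormal $k'$-frame in $U$ has an orbit of dimension at least }\dim U-k'.
\end{equation}
Note that $\dim U-k'=d-k$. Thus $\dim S\geq d-k\geq5$, and
\begin{equation}\label{eq:dims}
d/2<\dim U\leq d\leq 2\dim S+1 .
\end{equation}

\smallskip
\textbf{1. The case $k'=1$.} By \eqref{eq:orbit}, $S$ is transitive on the unit sphere of $U$, and $\dim U=n-k\neq 7$. So either $U$ is the defining representation of a classical group, or $S=\Spin(7)$ and $n\in\{9,10\}$, or $S=\Spin(9)$ and $n\in\{17,18,20,24\}$.

We rule out $\Spin(9)$ for $n=20,24$, where $k=4,8$ respectively. Here $p_*x=i_*f$, where $i:S^{15}\to V_{d,k}$ is the bottom sphere and $f\in\pi_{d-1}(S^{15})$ is the image of $\tau_S$ under an orbit map. We have $x=\tau$, because $\pi_{d-1}(\SO(d))=\Z/2$ for these values of $d$. The obstruction $p_*\tau$ has order two. It is the image under $i_*$ of a class detected by $\mathrm{Sq}^k$, since $S^d$ has $k-1$ vector fields and $\binom{15}{k}$ is odd \cite{SW}. The group $\pi_{d-1}(S^{15})$ is cyclic, so at the prime $2$ the class $f$ is an odd multiple of $\nu_{15}$ if $n=20$, and of $\sigma_{15}$ if $n=24$. We use the notation of \cite{Tod}.

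Let $h:S^{15}\to S^8$ be the $\Spin(9)$-equivariant Hopf map. Then $h\circ f$ lifts to $\SO(9)$, so it is homotopic to its composition with the antipodal map of $S^8$. Since $f$ is a suspension, this gives $(2h\mp[\iota_8,\iota_8])\circ f=0$, with the sign that makes the Hopf invariant of the first factor zero. At the prime $2$ this factor is an odd multiple of the suspension of $\sigma'\in\pi_{14}(S^7)$. Suspension is injective on $\pi_*(S^7)$, so $\sigma'\circ\nu_{14}=0$ or $\sigma'\circ\sigma_{14}=0$. Both classes have order $8$ \cite[Theorem 7.3, (7.19), Theorem 10.3]{Tod}, a contradiction.

\smallskip
\textbf{2. The case $k'\geq2$.} Now $n$ is even and $n-k<\dim U<n$. We claim that $x=\tau$. If $n\equiv2 \bmod 4$, then $U=\R^d$ has odd dimension, so $\mf h=\mf s$ and the claim follows. If $n\equiv0\bmod4$, it follows from $\pi_{d-1}(\SO(d))=\Z/2$.

If $U$ is a representation of one of the groups $\SO(m)$, $\SU(m)$, $\Sp(m)$, it is therefore the defining representation, by \cite{CC}. This covers $S=\Spin(8)$, since each of its irreducible representations factors through a quotient isomorphic to $\SO(8)$.

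Suppose that $S=\Spin(m)$, with $m=7$ or $m\geq9$, and that $U$ does not descend to $\SO(m)$. By \eqref{eq:dims}, $U$ is a basic spin representation, so its dimension is a power of two. Since $n/2<\dim U<n$, the largest power of two dividing $n$ also divides $n-\dim U$. Hence $n-\dim U\geq k$, a contradiction.

Suppose finally that $S$ is exceptional. For $\mathrm G_2$, the inequality $\dim S\ge d-k$ gives $n\in\{10,14\}$, and $\mathrm G_2$ has no irreducible representation of dimension $9$ or $13$. For the other groups, \eqref{eq:dims} leaves the adjoint representations and the representations of $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$ of real dimensions $26$, $54$, $112$. For an adjoint representation, the inequalities $n-k<\dim U<n$ leave the following possibilities:
\[
\begin{array}{c|c|c|c}
S& n& k'&\text{a subalgebra of }\mf s\\ \hline
\mathrm F_4&56&5&\mf{su}(3)\oplus\mf{su}(3)\\
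\mathrm E_6&80&8&\mf{su}(3)\oplus(\mf{su}(3)\oplus\mf{su}(3))\\
\mathrm E_7&134,\ 136&2,\ 6&\mf{su}(3)\oplus\mf{su}(6)\\
\mathrm E_8&256&10&\mf{su}(5)\oplus\mf{su}(5)
\end{array}
\]
In each row the first summand contains a $k'$-frame. This frame is fixed by the second summand, whose dimension exceeds $k'$. This contradicts \eqref{eq:orbit}.

\smallskip
\textbf{3. Conclusion.} The remaining pairs $(S,U)$ are:
\begin{itemize}
\item the classical groups in their defining representations;
\item $\Spin(7)$ on $\R^8$ with $d\leq9$, and $\Spin(9)$ on $\R^{16}$ with $d\leq17$;
\item $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$ on $\R^{26}$, $\R^{54}$, $\R^{112}$, with $d\leq31$, $63$, $127$ respectively.
\end{itemize}
The condition $n-k\leq\dim U<n$ forces $d\leq9$ if $\dim U\le 9$, $d\leq13$ if $\dim U\le12$, and $d\leq 23$ if $\dim U\leq16$. Together with \eqref{eq:dims}, this shows that the only non-trivial irreducible representations of dimension at most $d$, other than $U$, are
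\begin{itemize}
\item $\R^5$ for $\mf{sp}(2)$, $\R^6$ for $\mf{su}(4)$, $\R^7$ for $\mf{spin}(7)$ and the half-spin representations of $\mf{so}(8)$, all with $d\leq9$;
\item $\R^9$ for $\mf{spin}(9)$, with $d\leq17$.
\end{itemize}
All of these, and $U$, have dimension greater than $d/2$, and none is adjoint. Their complex irreducible constituents $V_0$ are fundamental representations, so the adjoint representation occurs exactly once in $V_0\otimes V_0^*$. When $\F=\C$ it does not occur in $V_0\otimes V_0$, on which the center acts non-trivially. This gives the last condition of \eqref{eq:large}.
\end{proof}

\subsection{A normal form for the curvature}\label{ssec:normal}

Assume from now on that $\mc H$ is $C^2$. We apply Proposition \ref{prop:top} to the restriction of $Q$ to a fiber of $SM\to M$. We obtain a large ideal $\mf s\subset\mf h$, on which we fix an invariant inner product.

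No other ideal $\mf s'$ of $\mf h$ is isomorphic to $\mf s$. Indeed, $\R^d$ has a single non-trivial irreducible $\mf s$-summand. The ideal $\mf s'$ would act on it through $\F$, hence trivially, and its complement has dimension less than $d/2$. By \S\ref{ssec:trans}, the bundle $\mathbf s:=Q\times_H\mf s\subset\mf{so}(\mc N)$ is therefore preserved by the flip.

Let $\theta$ be the $\mf s$-component of the connection form of $\mc H$ on $Q$, and let $\Omega$ be its curvature. This is an invariant $C^1$ two-form on $SM$ with values in $\mathbf s$, and it is also preserved by the flip. It does not vanish identically, since a flat bundle over $S^d$ is trivial.

We now describe a model for the pair $(\omega,\Omega)$. Let $(V,\rho)$ be an irreducible orthogonal representation of $\mf s$, and let $c\in\F\setminus\{0\}$. The transpose of $c$ is $\bar c$. On $W:=V\oplus V$ we set
\[
\omega_0((x,y),(x',y')):=\langle x,y'\rangle-\langle y,x'\rangle,\qquad \rho_0:=\rho\oplus\rho,
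\]
\[
C_0:=\mathrm{diag}(c,-\bar c),\qquad Z_0:=\mathrm{diag}(1,-1),
\]
and we define $\Omega_0\in\Lambda^2W^*\otimes\mf s$ by
\begin{equation}\label{eq:model}
\langle\Omega_0(z,z'),\xi\rangle:=\omega_0(C_0\rho_0(\xi)z,z'),\qquad\xi\in\mf s .
\end{equation}
The endomorphisms $\rho_0(\xi)$, $C_0$ and $Z_0$ are $\omega_0$-skew and commute with one another, except that the $\rho_0(\xi)$ do not commute among themselves. The operators $A_0(\xi):=C_0\rho_0(\xi)$ satisfy $[A_0(\xi),A_0(\eta)]=C_0A_0([\xi,\eta])$. Hence $C_0$ and $\rho_0$ are determined by the pair $(\omega_0,\Omega_0)$.

\begin{proposition}\label{prop:normal}
There is an invariant, flip-invariant, $\omega$-orthogonal splitting $E=E^0\oplus E^1$ of class $C^1$, with $\ker\Omega=\R X\oplus E^0$. Moreover, there are a non-trivial irreducible representation $(V,\rho)$ of $\mf s$ and $c\in\F\setminus\{0\}$ with the following property. For each $q\in Q$, the fiber of $(E^1,\omega,\Omega)$ under $q$ is isomorphic to $(W,\omega_0,\Omega_0)$, by an isomorphism that sends $E_u^1:=E^1\cap E_u$ and $E^1_s:=E^1\cap E_s$ to the first and second copies of $V$.
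\end{proposition}

\begin{proof}
A point $q\in Q$ identifies the fiber of $\mathbf s$ with $\mf s$. Define $A_q:\mf s\to\End E_u$ by
\[
\langle\Omega(x,y),\xi\rangle=\omega(A_q(\xi)x,y),\qquad x\in E_u,\ y\in E_s .
\]
Choosing a basis of $E_u$, we obtain an orbit $\mc O_q$ of $\GL_d(\R)$ in $\Hom(\mf s,\End\R^d)$. This orbit is constant along the frame flow.

Fix a point $q$ whose frame flow orbit is dense in $Q$. Then $A_q\neq0$, and $\mc O_{q'}\subset\overline{\mc O_q}$ for all $q'\in Q$. For $h\in H$, the point $qh$ also has a dense orbit, so each of $\mc O_q$ and $\mc O_{qh}$ lies in the closure of the other. Orbits of real algebraic groups are locally closed, so $\mc O_q=\mc O_{qh}$. In other words, the Lie group
\[
\{(b,h)\in\GL(E_u)\times H \mid bA_q(\xi)b^{-1}=A_q(\mathrm{Ad}_h\xi)\text{ for all }\xi\}
\]
surjects onto $H$. By Levi's theorem, there is a representation $\rho$ of $\mf s$ on the fiber of $E_u$ with $[\rho(\xi),A_q(\eta)]=A_q([\xi,\eta])$.

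This representation is non-trivial because $A_q\neq0$. By \eqref{eq:large}, it is the sum of an irreducible representation $V$ and a trivial one, and $A_q=c\rho\oplus0$ for some $c\in\F\setminus\{0\}$. The matrices $A_q(\xi)$ are normal for an invariant inner product. Hence $A_q$ is a minimal vector, and $\mc O_q$ is closed \cite{RS}. It follows that $\mc O_{q'}=\mc O_q$ for all $q'\in Q$.

Identifying $E_s$ with $E_u^*$ by means of $\omega$, we obtain the stated normal form at every point. The subspace $E^0:=E\cap\ker\Omega$ is symplectic and has constant rank. So $E^0$ and its $\omega$-orthogonal $E^1$ are $C^1$, and they are preserved by the flow and by the flip.
\end{proof}

The restriction of $(\omega,\Omega)$ to $E^1$ is $C^1$ and takes its values in a single orbit of the general linear group. Hence, given a smooth local section of $Q$, there are local $C^1$ frames of $E^1$ in which this pair equals $(\omega_0,\Omega_0)$. We call them \emph{adapted frames}. They need not respect the splitting $E^1=E_u^1\oplus E_s^1$, but at any one point we can arrange that they do.

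In adapted frames, $\rho_0$ and $C_0$ define an invariant action $\rho$ of $\mathbf s$ on $E^1$ and an invariant endomorphism $C$, both of class $C^1$. Let $Z$ be the endomorphism equal to $1$ on $E_u^1$ and to $-1$ on $E_s^1$. So far we only know that $Z$ is continuous.

Choose a continuous $\mathbf s$-invariant inner product on $E_u^1$, and give $E_s^1$ the dual one. An intertwiner between irreducible orthogonal representations is a similarity. Therefore
\begin{equation}\label{eq:conformal}
d\varphi_t|_{E^1(v)}=e^{\ell(v,t)Z}\circ(\text{an isometry commuting with }Z),
\end{equation}
where $\ell(v,t)$ tends to $\pm\infty$ uniformly and at least linearly as $t\to\pm\infty$.

\begin{lemma}\label{lem:odd}
Let $\mc T$ be a tensor bundle of odd order over $E^1$, and let $\mc T'\subset\mc T$ be a continuous subbundle preserved by the flow and by $Z$. Then every continuous invariant section of $\mc T/\mc T'$ vanishes.
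\end{lemma}

\begin{proof}
The eigenvalues $j$ of $Z$ on $\mc T/\mc T'$ are odd, hence non-zero. By \eqref{eq:conformal}, the flow multiplies norms in the $j$-eigenspace by $e^{j\ell}$. So no non-zero vector has a bounded orbit.
\end{proof}

\section{The transverse connection}\label{sec:conn}

\subsection{The stabilizer of the curvature}

Let $\mf k\subset\mf{gl}(W)$ be the Lie algebra of all $B$ such that $\Omega_0(B\cdot,\cdot)+\Omega_0(\cdot,B\cdot)=0$. It contains $Z_0$. Let $e:T(SM)\to E^1$ be the projection with kernel $\R X\oplus E^0$. In adapted frames we view $e$ as a $W$-valued $1$-form of class $C^1$.

\begin{lemma}\label{lem:k}
The following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The algebra $\mf k$ consists of the endomorphisms that commute with $\rho_0$ and are skew for the symmetric form $g_0:=\omega_0(C_0\cdot,\cdot)$.
\item If $D$ is a $\mf k$-valued $1$-form or $2$-form at a point of $SM$, and $D\wedge e=0$, then $D=0$.
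\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:model}, $B\in\mf k$ if and only if $\rho_0(\xi)B=B'\rho_0(\xi)$ for all $\xi$, where $-B'$ is the $g_0$-adjoint of $B$. We must show that this forces $B=B'$.

Let $\rho_i$ be the images under $\rho_0$ of an orthonormal basis of $\mf s$, so that $\sum_i\rho_i^2=-\mu$ with $\mu>0$. Multiplying $\rho_iB=B'\rho_i$ by $\rho_i$ on the left or on the right, and summing, we get
\[
\sum_i\rho_iB'\rho_i=-\mu B,\qquad\sum_i\rho_iB\rho_i=-\mu B' .
\]
Thus $N:=B-B'$ satisfies $\sum_i\rho_iN\rho_i=\mu N$, which gives $\sum_i\|\rho_iN+N\rho_i\|^2=0$ for the Hilbert--Schmidt norm. So $N$ anticommutes with $\rho_0(\mf s)$, and consequently commutes with $\rho_0([\mf s,\mf s])=\rho_0(\mf s)$. Hence $\rho_0(\mf s)N=0$, and $N=0$.

(ii) Write the isotypic decomposition $W\otimes\C=\bigoplus_jV_j\otimes W_j$. By (i), $\mf k$ acts only on the factors $W_j$. Moreover $\dim V_j\geq3$, since $\mf s\not\simeq\mf{su}(2)$. The complexified tangent space is spanned by $\ker e$ and by the pure tensors in the spaces $V_j\otimes W_j$.

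Suppose that $D$ is a $2$-form, and let $x,y$ be two of these spanning vectors. Given $j$ and $w\in W_j$, choose $u\in V_j$ outside the span of the first factors of $e(x)$ and $e(y)$. In the identity
\[
D(x,y)(u\otimes w)+D(y,u\otimes w)e(x)+D(u\otimes w,x)e(y)=0,
\]
the first term is independent of the other two. Hence $D(x,y)w=0$. The proof for $1$-forms is the same, with one vector fewer.
\end{proof}

\subsection{Torsion and curvature}

A continuous connection $\nabla$ on $E^1$ is \emph{admissible} if $\Omega\in\Lambda^2(E^1)^*\otimes\mathbf s$ is parallel, where $\mathbf s$ carries the connection $\theta$. In an adapted frame, this means that the connection form is
\[
\Theta=\rho_0(\theta)+\chi,
\]
with $\chi$ a continuous $\mf k$-valued $1$-form. Admissible connections exist, by a partition of unity.

\begin{proposition}\label{prop:conn}
There is a unique admissible connection $\nabla$ with $d^\nabla e=0$. It is invariant, and $\nabla_X$ is the Lie derivative along $X$. Its curvature is of class $C^1$, and in adapted frames it is given by
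\begin{equation}\label{eq:curv}
F=\rho_0(\Omega_0(e,e))+F_0(e,e),
\end{equation}
for a fixed non-zero $F_0\in\Lambda^2W^*\otimes\mf k$ that is invariant under $\rho_0(\mf s)$ and $\mf k$.
\end{proposition}

\begin{proof}
Start from any admissible connection, and put $T:=d^\nabla e$. Since $\Omega=\Omega(e,e)$, the Bianchi identity $d^\theta\Omega=0$ reads
\[
\Omega(T(Y_1,Y_2),eY_3)+\Omega(T(Y_2,Y_3),eY_1)+\Omega(T(Y_3,Y_1),eY_2)=0 .
\]
Taking $Y_1,Y_2\in\ker e$ shows that $T(Y_1,Y_2)=0$. Taking $Y_1\in\ker e$ and $Y_2,Y_3\in E^1$ shows that $T(Y_1,\cdot)|_{E^1}\in\mf k$. Adding a $\mf k$-valued $1$-form $D$ to the connection adds $D\wedge e$ to $T$. We can therefore arrange that $\ker e\subset\ker T$.

The class of $T|_{\Lambda^2E^1}$ modulo the subbundle $((E^1)^*\otimes\mf k)\wedge e$ does not depend on the admissible connection. It is thus a continuous invariant section of the quotient. This subbundle is preserved by $Z$, because $Z_0\in\mf k$. By Lemma \ref{lem:odd} the class vanishes, and a further correction gives $T=0$.

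Uniqueness follows from Lemma \ref{lem:k}(ii), and it implies invariance. The identity $T=0$ also gives
\begin{equation}\label{eq:bott}
\nabla_Yx=e([Y,x])\qquad\text{for $C^1$ sections $Y$ of $\ker e$ and $x$ of $E^1$.}
\end{equation}
In particular, $\nabla_X$ is the Lie derivative.

In an adapted frame we have $de=-\Theta\wedge e$, with $e$ of class $C^1$ and $\Theta$ continuous. The curvature $F=d\Theta+\Theta\wedge\Theta$ is a distribution of order at most one, so it can be multiplied by $C^1$ functions. Differentiating the equation for $de$ gives $F\wedge e=0$. By Lemma \ref{lem:k}(i), $F=\rho_0(\Omega)+F'$, where $F':=d\chi+\chi\wedge\chi$ is $\mf k$-valued. Hence
\begin{equation}\label{eq:bianchi1}
F'\wedge e=-\rho_0(\Omega)\wedge e .
\end{equation}
By Lemma \ref{lem:k}(ii), the bundle map $F'\mapsto F'\wedge e$ is injective, so it has a $C^1$ left inverse. Thus $F'$ is $C^1$.

Contracting \eqref{eq:bianchi1} with $Y\in\ker e$ gives $F'(Y,\cdot)\wedge e=0$, and hence $F'(Y,\cdot)=0$. So $F'=F_0(e,e)$, where $F_0$ is the unique solution of \eqref{eq:bianchi1} on $W$. By uniqueness, $F_0$ has all the symmetries of the right-hand side, and is therefore invariant under $\rho_0(\mf s)$ and $\mf k$.

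Suppose that $F_0=0$. Take $x,x',x''$ in the first copy of $V$ and $y$ in the second. Then \eqref{eq:bianchi1} says that $\langle\rho_0(\Omega_0(x,y))x',x''\rangle$ is symmetric in $(x,x')$. It is also skew in $(x',x'')$, so it vanishes. This contradicts $\Omega_0\neq0$.
\end{proof}

\subsection{Brackets}

Let $\omega_1$ be the restriction of $\omega$ to $E^1$. For $C^1$ sections $x,y$ of $E^1$, let $\beta(x,y)$ be the $E^0$-component of $[x,y]$. This defines a continuous invariant tensor $\beta:\Lambda^2E^1\to E^0$. We set $E_u^0:=E^0\cap E_u$ and $E_s^0:=E^0\cap E_s$.

\begin{lemma}\label{lem:beta}
The following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\beta(E_u^1,E_u^1)\subset E_u^0$, $\ \beta(E_s^1,E_s^1)\subset E_s^0$ and $\beta(E_u^1,E_s^1)=0$.
\item $\nabla_Y\omega_1=0$ for $Y\in\R X\oplus E^1$, while
\[
(\nabla_Y\omega_1)(x,y)=\omega(\beta(x,y),Y)\qquad\text{for }Y\in E^0 .
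\]
\item For $x\in E_u^1$ and $y\in E_s^1$, the endomorphism $F(x,y)$ is $\omega_1$-skew.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the first two cases, the orbit of $\beta(x,y)$ tends to zero as $t\to-\infty$ and as $t\to+\infty$, respectively. In the third case it is bounded, by \eqref{eq:conformal}.

(ii) We have $\nabla_X\omega_1=0$ by invariance. The restriction of $\nabla\omega_1$ to $E^1$ is a continuous invariant tensor of order three, so it vanishes by Lemma \ref{lem:odd}. The last formula is the identity $d\omega(Y,x,y)=0$, combined with \eqref{eq:bott}.

(iii) The continuous $1$-form $\nabla\omega_1$ vanishes on $E^1$ and satisfies $d^\nabla(\nabla\omega_1)=F\cdot\omega_1$. Evaluating on $C^1$ sections $x,y$ of $E^1$ gives
\[
F(x,y)\cdot\omega_1=-\nabla_{[x,y]}\omega_1=-\nabla_{\beta(x,y)}\omega_1 .
\]
Both ends of this identity are continuous and tensorial in $x,y$. We conclude by (i).
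\end{proof}

\section{Rigidity}\label{sec:proof}

\subsection{Regularity of the conformal block}

\begin{proposition}\label{prop:real}
Either $(M,g)$ has constant curvature, or $\operatorname{Re}c\neq0$. In the latter case, $E_u^1$ and $E_s^1$ are of class $C^1$, and $Z=Z_0$ in every adapted frame.
\end{proposition}

\begin{proof}
If $\operatorname{Re}c\neq0$, then $E_u^1$ and $E_s^1$ are the two spectral subspaces of $C$ on either side of the imaginary axis. This gives the last assertion. If $\F=\R$, there is nothing more to prove. We distinguish the two other cases.

\emph{Case 1: $\F=\HH$.} By Lemma \ref{lem:k}(i), $\mf k\simeq\mf{sp}(1,1)$, which is simple. The values of $F_0$ span a non-zero ideal of $\mf k$, hence all of $\mf k$. Decompose $F_0$ according to the eigenvalues of $Z_0$. We find that the elements $F_0(x,y)$, with $x$ in the first copy of $V$ and $y$ in the second, span the centralizer of $Z_0$ in $\mf k$.

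By \eqref{eq:curv} and Lemma \ref{lem:beta}(iii), this centralizer preserves $\omega_0$. It also preserves $g_0$, so it commutes with $C_0$. On the other hand, every $b\in\HH$ acting on the first copy of $V$ extends to a $g_0$-skew element of this centralizer. Thus $c$ is central in $\HH$, so it is real and non-zero.

\emph{Case 2: $\F=\C$ and $\operatorname{Re}c=0$.} Then $C_0=\mathrm{diag}(c,c)$ is central in the commutant of $\rho_0$. By Lemma \ref{lem:k}(i), $\mf k$ preserves $\omega_0$, and hence $\nabla\omega_1=0$. Since $d^\nabla e=0$, the invariant $C^1$ form $\omega(e\cdot,e\cdot)$ is closed.

The flip changes the sign of this form and acts trivially on $H^2(SM,\R)$, so the form is exact. The associated endomorphism $P$ is the projection of $E$ onto $E^1$. By Lemma \ref{lem:exact} it has a single eigenvalue, and so $E^0=0$. Now \eqref{eq:conformal} and Theorem \ref{thm:yue} show that the curvature is constant.
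\end{proof}

\subsection{The unstable Jacobian}

Assume that $\operatorname{Re}c\neq0$. Projecting $\nabla$ to $E_u^1$ gives a continuous invariant connection $\nabla^u$. Choose a nowhere vanishing $C^1$ section $\sigma$ of the line bundle $|\det E_u^1|$, and define a continuous $1$-form $a$ on $SM$ by $\nabla^u\sigma=-a\otimes\sigma$. Since $\nabla_X$ is the Lie derivative,
\begin{equation}\label{eq:jac}
\int_0^ta(X)(\varphi_sv)\,ds=\log\big|\det\big(d\varphi_t|_{E_u^1(v)}\big)\big|,
\end{equation}
where the determinant is measured by $\sigma$. In particular, the average $\kappa$ of $a(X)$ is positive.

\begin{proposition}\label{prop:key}
We have $da=\kappa\,\omega$, and $\beta:\Lambda^2E_u^1\to E_u^0$ is surjective.
\end{proposition}

\begin{proof}
In an adapted frame, write $\Theta$ in blocks with respect to $W=V\oplus V$. Let $\Theta_{uu}$ be the first diagonal block, and let $b,b'$ be the off-diagonal blocks. The latter are, up to constants, the components of $\nabla Z$. They vanish on $X$ by invariance, and on $E^1$ by Lemma \ref{lem:odd}. The form $a$ differs from $-\tr\Theta_{uu}$ by the differential of a $C^1$ function, so
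\begin{equation}\label{eq:psi}
\Psi:=da=-\tr F_{uu}+\tr(b\wedge b').
\end{equation}
Thus $\Psi$ is continuous. It is invariant because $\nabla^u$ is. Write $\Psi=\omega(P\cdot,\cdot)$. By Lemma \ref{lem:exact}, $P-\kappa$ is nilpotent. In particular, $\Psi$ is \emph{non-degenerate} on $E$.

We first show that the values of $\beta$ span $E^0$. Let $Y\in E^0$ be $\omega$-orthogonal to these values. By Lemma \ref{lem:beta}(ii), $\nabla_Y\omega_1=0$. Then $\chi(Y)$ preserves both $\omega_0$ and $g_0$, so it commutes with $C_0$, and hence with $Z_0$. This means that $b(Y)=b'(Y)=0$. Moreover $F(Y,\cdot)=0$ by \eqref{eq:curv}. By \eqref{eq:psi}, $Y$ lies in the kernel of $\Psi$, and so $Y=0$. As $E^0$ is symplectic, the claim follows. The surjectivity statement is then a consequence of Lemma \ref{lem:beta}(i).

Next, \eqref{eq:curv} and \eqref{eq:psi} show that $E^0$ and $E^1$ are $\Psi$-orthogonal, and that $\Psi|_{E^1}$ is invariant under $\rho(\mathbf s)$. Hence $P$ preserves $E^1$ and commutes with $\rho$ there. It also preserves $E_u$, since it is continuous and commutes with the flow. So the restriction of $P-\kappa$ to $E_u^1$ is a nilpotent element of the division algebra $\F$, and it vanishes.

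It follows that the continuous closed form $\Psi_0:=\Psi-\kappa\omega$ has $\R X\oplus E^1$ in its kernel. For $C^1$ sections $x,y$ of $E^1$ and any smooth vector field $Y$, we then have
\[
0=d\Psi_0(x,y,Y)=-\Psi_0([x,y],Y)=-\Psi_0(\beta(x,y),Y).
\]
Since the values of $\beta$ span $E^0$, we conclude that $\Psi_0=0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:real}, we may assume that $\operatorname{Re}c\neq0$. Let $m$ and $r$ be the ranks of $E_u^1$ and $E_u^0$. By Proposition \ref{prop:key}, the continuous form $a-\kappa\alpha$ is closed. Let $u\in H^1(SM,\R)$ be its cohomology class.

Consider a periodic orbit $\gamma$ of period $T$. By \eqref{eq:conformal}, its return map on $E_u^1$ is a similarity, of ratio $e^{\ell}$ say. By \eqref{eq:jac},
\[
m\ell=\int_\gamma a=\kappa T+\langle u,\gamma\rangle .
\]
The return map on $E_u^0$ is a quotient of the return map on $\Lambda^2E_u^1$, by Proposition \ref{prop:key}. All its eigenvalues therefore have modulus $e^{2\ell}$. Hence the unstable Jacobian $J^u(\gamma)$ of the orbit satisfies
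\begin{equation}\label{eq:final}
\log J^u(\gamma)=(m+2r)\ell=\frac{m+2r}{m}\big(\kappa T+\langle u,\gamma\rangle\big).
\end{equation}

The orbit obtained by reversing the closed geodesic has the same period. It has the same unstable Jacobian, because the return map is symplectic. Its pairing with $u$ is the opposite one, because $u$ is pulled back from $M$. Thus \eqref{eq:final} gives $\langle u,\gamma\rangle=0$.

So $T^{-1}\log J^u(\gamma)$ takes the same value on all periodic orbits. By Liv\v sic's theorem, the infinitesimal unstable Jacobian is cohomologous to a constant. The Liouville measure is the equilibrium state of the negative of this function, so it is the measure of maximal entropy. By Theorem \ref{thm:katok}, $(M,g)$ is locally symmetric.
\end{proof}

\begin{remark}\label{rem:smooth}
If $\mc H$ is $C^\infty$, then $E^0$, $E^1$, $C$ and $\beta$ are smooth. When $\operatorname{Re}c\neq0$, Proposition \ref{prop:key} shows that $E_u=E_u^1\oplus\beta(\Lambda^2E_u^1)$ is smooth, and so is $E_s$, by the flip. Local symmetry then follows from \cite{BFL,BCG}, without Theorem \ref{thm:katok}.
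\end{remark}

\begin{remark}
The restriction on $n$ is used only to obtain a large ideal $\mf s$ along which the curvature is non-zero. For $n=6,12,16$, the theorem therefore remains valid whenever the frame flow is ergodic, since $\mf s=\mf{so}(d)$ is then large and $S^d$ is not parallelizable.
\end{remark}

\end{document}
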